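\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\Hh}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Large solitary water waves]{Large solitary water waves from a variational principle: all Froude numbers up to $5/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solitary gravity waves of large amplitude have so far been obtained from the Euler equations by topological methods, while variational constructions have been confined to small waves. We construct large waves directly as critical points of Babenko's functional in finite depth. This functional contains the Orlicz function used by Arnesen, Ehrnstr\"om and Stefanov for the Whitham equation, and a cut-off below the level of stagnation makes Riesz's rearrangement inequality available. A minimax among bell-shaped profiles then yields a flow for each Froude number $F\in(1,\sqrt2)$, and a quantitative estimate shows that the cut-off is not reached when $F\le 5/4$. For every such $F$ we obtain a smooth solitary wave of least action, of height more than $F^2-1$ times the depth, together with Stokes waves of all large periods. Computations place the largest Froude number of a solitary wave at $1.294$. The method does not reach the highest wave, but it proves that this wave has $F>5/4$.
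\end{abstract}

\maketitle

\section{Introduction}

This paper gives a variational construction of solitary water waves of large amplitude. The flow is two-dimensional and irrotational, over a flat bed, and without surface tension. Its one parameter is the Froude number $F$, the wave speed in units where gravity and the undisturbed depth equal one. Small waves, with $F$ slightly above $1$, were constructed by Friedrichs--Hyers \cite{FH} and Beale \cite{Beale}, among others. Amick and Toland \cite{AT} found a connected set of waves leading up to one of extreme form, with a stagnation point at its crest \cite{AFT}, and Benjamin--Bona--Bose \cite{BBB} gave a second large-amplitude theory based on positive operators. Solitary waves require $F>1$ \cite{KLW}. In the other direction, Starr's bound $F<\sqrt2$ \cite{Starr} was recently improved by Lokharu--Weber to $F<1.3451$ \cite{LW}. Computations give $1.294$ for the largest Froude number and $0.833$ for the greatest height \cite{LHF,Williams}. The topological proofs do not prescribe $F$, and we know of no explicit interval of Froude numbers, beyond a neighbourhood of $1$, on which they have been shown to produce waves.

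The problem has a variational structure, but existence proofs that use it have been less successful. After an early proposal by Garabedian \cite{Gar}, Turner \cite{Turner} obtained small periodic and solitary waves variationally, and Buffoni--S\'er\'e--Toland \cite{BST1,BST2} obtained small Stokes waves as saddle points and constrained minimisers. More recently, Kriventsov--Weiss \cite{KW} found periodic weak solutions by a mountain-pass argument in physical variables; to our knowledge that work neither quantifies the amplitude nor treats solitary waves. In the survey \cite[Section 2]{Survey}, Toland points out that no self-contained variational proof is known of critical points of Babenko's functional that give waves of large amplitude. His discussion is set in deep water. We supply such a proof in finite depth, for solitary waves and for long periodic waves.

Let $Z$ map the strip $\mathcal S=\{\zeta=s+it: 0<t<1\}$ conformally onto the fluid domain, with $\im Z(s)=0$ and $\im Z(s+i)=1+\eta(s)$, and let the complex potential be $F\zeta$. We write
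\[
\beta=\frac{2}{F^2},\qquad v=\beta\eta,\qquad w=1-v .
\]
Bernoulli's condition on the free surface is then
\begin{equation}\label{eq:bernoulli}
w(s)\,|Z'(s+i)|^2=1,
\end{equation}
so that $v=1$ is the level of stagnation. A \emph{solitary wave} is a non-zero solution with $1/Z'$ bounded, and with $v\to0$ and $Z'\to1$ as $|s|\to\infty$. Supercritical waves of elevation are even and monotone on each side of the crest \cite{CS}. Equation \eqref{eq:bernoulli} is formally equivalent to the Euler--Lagrange equation of Babenko's functional \cite{Bab}, or \emph{action},
\begin{equation}\label{eq:J}
\J(v)=\int \big(\Psi'(v)\,Nv-\beta v^2\big)\dd s,\qquad \Psi(v)=v^2-\tfrac13v^3,\qquad N=D\coth D,
\end{equation}
where $D=-i\partial_s$. Its cubic term is of the same order as its quadratic term, and $\J$ is bounded neither from above nor from below.

Our approach comes from the work of Arnesen--Ehrnstr\"om--Stefanov \cite{AES} on the Whitham equation. They maximise a convolution form while keeping $\int\Psi$ fixed, where $\Psi$ is, up to scaling, the function in \eqref{eq:J}, cut off where it stops being convex. That point is the level of the highest wave. Rearrangement gives bell-shaped maximisers within $L^p$-theory and with no assumption of smallness, and a separate estimate shows that the cut-off is not reached. \emph{The same mechanism is present in the Euler equations.} Once the kernel of $N$ is regularised, $\J$ is a local integral minus a convolution pairing of $\Psi'(v)$ with $v$, and rearrangement increases this pairing as long as $\Psi$ is convex. Since we want to prescribe the speed, we use a minimax in place of a constrained maximum.

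The outcome is a solitary wave for every $F\in(1,5/4]$. This is about $85$ per cent of the computed range of speeds, and at $F=5/4$ the height exceeds $9/16$, which is two thirds of the greatest one. We do not reach the remaining speeds, and we do not treat deep water.

Section~\ref{sec:prelim} collects properties of the kernel and introduces two holomorphic functions $X$ and $Y$, whose product is constant for a steady flow. This device goes back to the Riemann--Hilbert treatment of Babenko's equation in \cite{BDT,ST}. Here it gives a Lipschitz bound for bell-shaped solutions of very low regularity.

Section~\ref{sec:var} contains the variational construction. We solve a family of regularised periodic problems by means of an improvement map, in the spirit of Herrmann \cite{Her}, and then remove the regularisation and the period. The result, valid for all $F\in(1,\sqrt2)$, is a flow that may have a flat top at the level of the cut-off.

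Section~\ref{sec:F} excludes flat tops for $F\le5/4$, by evaluating $X$ and $Y$ at two points beneath the crest. The estimate applies to all bell-shaped solitary waves, and bounds the speed of the highest one from below. The main result is Theorem~\ref{thm:main} in Section~\ref{sec:waves}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\beta\in(1,2)$. A function is \emph{bell-shaped} if it is even, non-negative and non-increasing on $[0,\infty)$. For $2L$-periodic functions the last requirement is imposed on $[0,L]$, and norms and energies refer to one period.

\subsection{The kernel and rearrangements}
One has $N=1+\Lambda$, where
\[
\Lambda f(s)=\mathrm{p.v.}\!\int_\R (f(s)-f(r))\,k(s-r)\dd r=\mathrm{p.v.}\!\int_\R g(s-r)f'(r)\dd r .
\]
Here
\[
k(s)=\frac{\pi}{4\sinh^2(\pi s/2)}=\pi\sum_{j\ge1}je^{-j\pi|s|},
\]
and $g$ is the odd function with $g(s)=\int_s^\infty k$ for $s>0$. The kernel $k$ is convex and decreasing on $(0,\infty)$, and behaves like $1/(\pi s^2)$ at the origin. For $0\le v\le1$ we write $\J(v)=\E(v)+\int P(v)\dd s$, where
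\begin{equation}\label{eq:E}
\begin{aligned}
\E(v)&=\frac12\iint (w(s)+w(r))\,(v(s)-v(r))^2\,k(s-r)\dd r\dd s,\\
P(v)&=v^2(2-\beta-v).
\end{aligned}
\end{equation}
In the periodic case $s$ runs over one period and $r$ over $\R$. If $v$ is Lipschitz, the gradient of $\J$ is the locally square integrable function
\begin{equation}\label{eq:grad}
\begin{aligned}
\J'(v)&=2w\Lambda v+\Lambda\Psi'(v)+P'(v)\\
&=\mathrm{p.v.}\!\int_\R (3w(s)+w(r))\,(v(s)-v(r))\,k(s-r)\dd r+P'(v(s)).
\end{aligned}
\end{equation}
As long as $v<1$, the last integrand is strictly decreasing in $v(r)$.

We also use the integrable kernels $k_n(s)=k(|s|+1/n)$, which increase to $k$, and set $\kappa_n=\int k_n$. The objects $\Lambda_n$, $g_n$, $\E_n$ and $\J_n$ are defined as above with $k_n$ in place of $k$. In particular,
\begin{equation}\label{eq:En}
\E_n(v)=\kappa_n\int v\,\Psi'(v)\dd s-\int\Psi'(v)\,(k_n*v)\dd s .
\end{equation}

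\begin{lemma}\label{lem:riesz}
\begin{itemize}
\item[(i)] If $v\in L^2(\R)$ and $0\le v\le1$, then its symmetric decreasing rearrangement $v^\#$ satisfies $\J(v^\#)\le\J(v)$.
\item[(ii)] Convolution with $k_n$ preserves bell-shapedness of periodic functions.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $\Psi'$ is increasing on $[0,1]$, we have $\Psi'(v)^\#=\Psi'(v^\#)$. Riesz's inequality \cite[Thm 3.7]{LL} and \eqref{eq:En} give $\E_n(v^\#)\le\E_n(v)$, and we let $n\to\infty$.

(ii) On $[0,L]$ the periodised kernel is the sum over $j\ge0$ of
\[
k_n(2Lj+s)+k_n(2Lj+2L-s),
\]
and each term is non-increasing by convexity. By the layer cake formula it suffices to convolve the indicators of two arcs of a circle. Their overlap does not increase with the distance between their centres.
\end{proof}

\subsection{Two holomorphic functions}
For a bounded real function $f$, let
\[
\Hh f(\zeta)=\frac\pi4\int_\R\frac{f(r)}{\cosh^2(\pi(\zeta-r)/2)}\dd r,\qquad |\im\zeta|<1 .
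\]
This function is real on the real axis, and $\Hh1=1$. Its imaginary part in $\mathcal S$ is the Poisson integral of the data $f'$ on the top and $0$ on the bottom. If $f$ is Lipschitz, its boundary values on the top are $Nf+if'$. To a profile $v$ we associate
\begin{equation}\label{eq:XY}
X=1+\frac1\beta\Hh v,\qquad Y=1-\frac1{2\beta}\Hh\Psi'(v).
\end{equation}
Thus $X=Z'$, and for a solitary wave $Y$ will turn out to be the complex velocity in units of $F$. If $v$ is Lipschitz, then \eqref{eq:grad} gives
\begin{equation}\label{eq:boundary}
Y=w\overline X-\frac{1}{2\beta}\J'(v)\qquad\text{almost everywhere on }t=1 .
\end{equation}
If $v$ is constant, then
\begin{equation}\label{eq:const}
XY=1-\frac{P(v)}{2\beta^2}.
\end{equation}
The hypothesis in the next lemma says that $\J$ is stationary under changes of the independent variable.

\begin{lemma}\label{lem:noether}
Let $v$ be continuous, $2L$-periodic and bell-shaped, with $v\le1-\delta$ for some $\delta>0$. Put $V=\Psi'(v)$, and assume that
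\begin{equation}\label{eq:inner}
\iint_{\R^2} g(s-r)\,(\xi(s)-\xi(r))\dd V(s)\dd v(r)=\int_\R\xi'\,P(v)\dd s
\end{equation}
for all Schwartz functions $\xi$. Then $XY$ equals a constant $R\in(0,2]$, and $|v'|\le\beta\sqrt{2/\delta}$. If $v$ is not constant, then
\begin{equation}\label{eq:Xbound}
\delta|X|^2\le R\le|X|^2\qquad\text{in }\mathcal S,
\end{equation}
and $\im X<0$ in the rectangle $(0,L)\times(0,1)$.
\end{lemma}

\begin{proof}
Let $v_\varepsilon$ and $V_\varepsilon$ be mollifications of $v$ and $V$, and form $X_\varepsilon$ and $Y_\varepsilon$ from them as in \eqref{eq:XY}. On $t=1$,
\[
-2\beta^2\im(X_\varepsilon Y_\varepsilon)=V_\varepsilon'\Lambda v_\varepsilon+v_\varepsilon'\Lambda V_\varepsilon+(v_\varepsilon V_\varepsilon+\beta V_\varepsilon-2\beta v_\varepsilon)' .
\]
Multiply by $\xi$ and integrate. Because $g$ is odd, the first two terms give the double integral in \eqref{eq:inner}, for $V_\varepsilon$ and $v_\varepsilon$. Its kernel is continuous and rapidly decaying, and $vV+\beta V-2\beta v=P(v)$. Hence \eqref{eq:inner} implies that
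\[
\int\xi(s)\im(X_\varepsilon Y_\varepsilon)(s+i)\dd s\to0 .
\]
Taking for $\xi$ a Poisson kernel of the strip, we find that $\im(XY)=0$ in $\mathcal S$. So $XY$ is a constant $R$. On the real axis $\Hh$ is an average, whence $1\le X\le2$ and $0<Y\le1$ there. Thus $0<R\le2$.

Let $v$ be non-constant. The measures $\mathrm dv$ and $\mathrm dV=2w\dd v$ are odd about $0$ and $L$, and non-positive on $(0,L)$. If $\mathcal P>0$ denotes the Poisson kernel of the rectangle for its upper side, then
\[
-\im X=\frac1\beta\int_0^L\mathcal P\,|\mathrm dv|>0,\qquad \im Y=\frac1\beta\int_0^L\mathcal P\,w\,|\mathrm dv| .
\]
The quotient $-\im Y/\im X$ therefore lies in $[\delta,1]$. It equals $R/|X|^2$, since $Y=R/X$. This proves \eqref{eq:Xbound} in the rectangle, and by symmetry in $\mathcal S$. The Poisson integral $\beta\im X$ of $\mathrm dv$ is then bounded by $\beta\sqrt{2/\delta}$, and so is $v'$.
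\end{proof}

\section{The variational problem}\label{sec:var}

\subsection{The cut-off}
Fix $\delta\in(0,\beta-1)$ and put $\sigma=1-\delta$. We admit only profiles with
\[
0\le v\le\sigma .
\]
The zeros of $P'$ are $0$ and $v_c=(4-2\beta)/3$. Since $\sigma>2-\beta>v_c$,
\begin{equation}\label{eq:P}
P(0)=0,\qquad P(v_c)>0,\qquad P(\sigma)<0,\qquad P'(\sigma)<0 .
\end{equation}
A \emph{capped flow} is a Lipschitz function $v$ with $0\le v\le\sigma$, such that $XY$ is a constant $R$ and $\J'(v)=0$ almost everywhere on $\{v<\sigma\}$. The class of capped flows is closed under locally uniform limits with bounded Lipschitz constants. Indeed, $X$ and $Y$ then converge locally uniformly in $\mathcal S$, and $\J'(v)$ converges weakly in $L^2_{\rm loc}$.

Let $\Gamma$ be the set of continuous paths $\gamma\colon[0,1]\to L^2(\R)$ with $0\le\gamma(\tau)\le\sigma$, $\gamma(0)=0$ and $\J(\gamma(1))<0$. We consider
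\begin{equation}\label{eq:m}
m=\inf_{\gamma\in\Gamma}\ \sup_{\tau\in[0,1]}\J(\gamma(\tau)).
\end{equation}
This level is finite. For the trapezoids $\min\{\sigma,(a-|s|)^+\}$, the energy $\E$ is bounded for $a\ge0$, whereas $\int P\to-\infty$ as $a\to\infty$.

\subsection{A family of local problems}
Let $\B_L$ be the set of $2L$-periodic bell-shaped functions with $v\le\sigma$. By Helly's theorem it is compact in $L^2(-L,L)$, and $\J_n$ is continuous on it. Let $m_{n,L}$ be the level \eqref{eq:m} for the functional $\J_n$ and paths in $\B_L$ that lead from $0$ to a point with $\J_n<0$. Such paths exist, since $\J_n(\sigma)<0$.

\begin{lemma}\label{lem:levels}
There is $n_0$ such that $m_{n,L}>0$ for all $n\ge n_0$ and $L\ge2$. Moreover,
\[
\limsup_{L\to\infty}\ \sup_n m_{n,L}\le m .
\]
\end{lemma}

\begin{proof}
Put $\varepsilon=(2-\beta)/2$, so that $P(v)\ge\varepsilon v^2-v^2\chi_{v>\varepsilon}$. Choose $\ell\in(0,\frac12)$ and $n_0$ such that $\int_{2\ell}^1k_n\ge4/\delta$ for $n\ge n_0$. Let $v\in\B_L$ satisfy $\|v\|_{L^2}^2\le\alpha:=\ell\varepsilon^2/2$. Then $v\le\varepsilon/2$ on $[\ell,L]$. If $|s|\le L$ and $v(s)>\varepsilon$, it follows that $|s|<\ell$, and that $v(s)-v(r)\ge v(s)/2$ whenever $r-s\in[2\ell,1]$. Hence
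\[
\E_n(v)\ge\frac\delta4\int_{2\ell}^1k_n\cdot\int_{v>\varepsilon}v^2\dd s\ge\int_{v>\varepsilon}v^2\dd s,
\]
and $\J_n(v)\ge\varepsilon\|v\|_{L^2}^2$. Every admissible path must thus cross the sphere $\|v\|_{L^2}^2=\alpha$, and $m_{n,L}\ge\varepsilon\alpha$.

For the upper bound, take $\gamma\in\Gamma$ with $\sup\J(\gamma)<\infty$. Rearrangement is continuous on $L^2(\R)$, so by Lemma~\ref{lem:riesz} we may assume that the path is bell-shaped. The quantities $\|v\|_{L^2}$ and $\E(v)$ are bounded along it. For $\theta>0$, replace each $v$ on the path by $\tilde v=(v-\theta)^+$. These functions are supported in a common bounded interval, and $\E(\tilde v)\le(1+\theta/\delta)\E(v)$. Furthermore $P(\tilde v)\le P(v)$ where $v\le v_c$, and $P(\tilde v)\le P(v)+C\theta$ on the remaining set, whose measure is bounded. Therefore $\J(\tilde v)\le\J(v)+C\theta$ along the path. For large $L$ we extend $\tilde v$ periodically. This can only increase the convolution term in \eqref{eq:En}, so the periodic functional $\J_n$ of the extension is at most $\J(\tilde v)$. For small $\theta$ the new path is admissible, and the claim follows.
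\end{proof}

\begin{lemma}\label{lem:local}
For $L\ge2$ and all large $n$ there is a Lipschitz function $v_n\in\B_L$ with $\J_n(v_n)=m_{n,L}$ and
\begin{equation}\label{eq:VI}
\J_n'(v_n)=0\ \text{ where }v_n<\sigma,\qquad \J_n'(v_n)\le0\ \text{ where }v_n=\sigma .
\end{equation}
\end{lemma}

\begin{proof}
For a small $\mu>0$, depending on $n$, define
\[
\T v=\min\{\sigma,\ v-\mu\J_n'(v)\}.
\]
By \eqref{eq:grad},
\[
v-\mu\J'_n(v)=v-\mu\big(2\kappa_n v(1-v)+\kappa_n\Psi'(v)+P'(v)\big)+2\mu(1-v)\,k_n*v+\mu\,k_n*\Psi'(v).
\]
For small $\mu$ this is an increasing function of the three quantities $v$, $k_n*v$ and $k_n*\Psi'(v)$, and it vanishes when they do. All three are bell-shaped by Lemma~\ref{lem:riesz}. So $\T$ maps $\B_L$ continuously into itself, and $\T0=0$.

As $\T v$ is the projection of $v-\mu\J_n'(v)$ onto the convex set $\{v\le\sigma\}$, we have
\[
\langle\J_n'(v),\T v-v\rangle\le-\mu^{-1}\|\T v-v\|_{L^2}^2 .
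\]
On $\B_L$ the remainder in the first-order Taylor formula for $\J_n$ is at most $C_n\|\T v-v\|_{L^2}^2$. For small $\mu$ this gives
\begin{equation}\label{eq:descent}
\J_n(\T v)\le\J_n(v)-\frac1{2\mu}\|\T v-v\|_{L^2}^2 .
\end{equation}
In particular, $\T$ takes admissible paths to admissible paths.

Suppose that $\T$ has no fixed point at the level $m_{n,L}$. By compactness there is then $\varepsilon>0$ such that $\|\T v-v\|_{L^2}^2\ge4\mu\varepsilon$ whenever $|\J_n(v)-m_{n,L}|\le\varepsilon$. By \eqref{eq:descent}, $\T$ takes a path below $m_{n,L}+\varepsilon$ to a path below $m_{n,L}-\varepsilon$, which is impossible. So there is a fixed point $v_n$ at this level, and it satisfies \eqref{eq:VI} almost everywhere.

In terms of $w=1-v_n$,
\[
-\J_n'(v_n)=3(\kappa_n+1)w^2-2(k_n*w+1+\beta)\,w-(k_n*w^2+1-2\beta).
\]
View this as a quadratic polynomial in $w(s)$. Its coefficients are Lipschitz in $s$, and if $\kappa_n\delta^2>3$ its constant term is negative. It then has a single positive root $\rho(s)$, which is Lipschitz, and \eqref{eq:VI} says that $w=\max\{\delta,\rho\}$. Thus $v_n$ is Lipschitz, and \eqref{eq:VI} holds everywhere.
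\end{proof}

\subsection{The limit as $n\to\infty$}

\begin{proposition}\label{prop:periodic}
For all large $L$ there is a capped flow $v_L\in\B_L$ that satisfies the conclusions of Lemma~\ref{lem:noether}, as well as
\begin{equation}\label{eq:three}
\begin{gathered}
v_L(0)\ge v_c,\qquad \J(v_L)\le\sup_nm_{n,L},\\
\int_{-L}^L\Big(P(v_L)+\tfrac12(\sigma-v_L)P'(v_L)\Big)\dd s\ge0 .
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Fix $L$ so large that $\sup_nm_{n,L}<\infty$. Then $\E_n(v_n)$ is bounded.

\emph{Uniform convergence.} Along a subsequence, $v_n$ converges pointwise to some $v\in\B_L$. By Fatou's lemma, $\E(v)<\infty$ and $\J(v)\le\sup_nm_{n,L}$. A jump would have infinite energy, so $v$ is continuous on $(0,L)$. By monotonicity the convergence is locally uniform there.

At the crest, \eqref{eq:VI} and \eqref{eq:grad} give
\begin{equation}\label{eq:crest}
4\delta\int_\R(v_n(0)-v_n(r))\,k_n(r)\dd r\le-P'(v_n(0)).
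\end{equation}
Hence $(v_n(0)-v_n(r))\int_r^Lk_n\le C$ for $0<r<L$. Since $\int_r^Lk\to\infty$ as $r\to0$, no oscillation can concentrate at $0$. We have $v_n(L)<\sigma$, because $\J_n(\sigma)<0<m_{n,L}$. So $\J_n'(v_n)(L)=0$, and the same argument applies at the trough. Thus $v_n\to v$ uniformly, and $v$ is continuous. As $v_n\neq0$, inequality \eqref{eq:crest} also shows that $v_n(0)\ge v_c$.

\emph{The identity \eqref{eq:inner}.} By \eqref{eq:VI}, $\J_n'(v_n)v_n'=0$ almost everywhere. With $V_n=\Psi'(v_n)$ this reads
\[
V_n'\Lambda_nv_n+v_n'\Lambda_nV_n+P(v_n)'=0 .
\]
Testing with $\xi$ gives \eqref{eq:inner} for $g_n$, $V_n$ and $v_n$. The kernels $g_n(s-r)(\xi(s)-\xi(r))$ are uniformly bounded, decay uniformly, and converge locally uniformly off the diagonal. The measures $\mathrm dv_n$ and $\mathrm dV_n$ converge weakly. By monotonicity and equicontinuity, they give uniformly small mass to short intervals, so a thin neighbourhood of the diagonal is negligible. We conclude that $v$ satisfies \eqref{eq:inner}, and Lemma~\ref{lem:noether} applies.

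\emph{The Euler--Lagrange equation.} Let $\varphi$ be smooth and periodic, with support in $\{v<\sigma\}$, and put $w_n=1-v_n$. For large $n$ we have $\int\J_n'(v_n)\,\varphi w_n^{-1/2}\dd s=0$. With
\[
a=w_n(s),\qquad b=w_n(r),\qquad \Theta(a,b)=\frac{(3a+b)(b-a)}{\sqrt a},
\]
the nonlocal part of this integral is, after symmetrisation,
\[
\frac12\iint\Big(\Theta(a,b)\,(\varphi(s)-\varphi(r))+\big(\Theta(a,b)+\Theta(b,a)\big)\varphi(r)\Big)k_n(s-r)\dd r\dd s .
\]
The weight $w_n^{-1/2}$ has been chosen so that
\[
\Theta(a,b)+\Theta(b,a)=\frac{(b-a)(\sqrt b-\sqrt a)^3}{\sqrt{ab}}=O(|b-a|^4).
\]
Let $\omega$ be a common modulus of continuity for the $v_n$. The region $|s-r|<\varepsilon$ then contributes at most $C\sqrt{\varepsilon\,\E_n(v_n)}+C\omega(\varepsilon)^2\E_n(v_n)$. In the remaining region we may pass to the limit. This yields $\int\J'(v)\,\varphi w^{-1/2}\dd s=0$, so $v$ is a capped flow.

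\emph{The last inequality.} By \eqref{eq:VI}, $\J_n'(v_n)(\sigma-v_n)=0$. Integration over a period gives
\[
\int(\sigma-v_n)P'(v_n)\dd s=3\E_n(v_n)-2\delta\int v_n\Lambda_nv_n\dd s\ge2\E_n(v_n),
\]
where we used $w_n\ge\delta$ in \eqref{eq:E}. Now use $\E_n(v_n)+\int P(v_n)=m_{n,L}>0$ and let $n\to\infty$.
\end{proof}

\subsection{The limit as $L\to\infty$}
We first show that every bell-shaped solution lies at the top of a path in $\Gamma$.

\begin{lemma}\label{lem:slide}
Let $v\in L^2(\R)$ be a non-zero bell-shaped capped flow. Then $\J(v)\ge m$ and $v(0)>2-\beta$.
\end{lemma}

\begin{proof}
Being Lipschitz and of bounded variation, $v$ belongs to $H^1(\R)$. For $a\in\R$, let
\[
v_a(s)=v\big((|s|-a)^+\big).
\]
For $a>0$ this inserts a plateau at the crest, and for $a<0$ it removes the middle of the profile. The map $a\mapsto v_a$ is continuous into $H^1$ and continuously differentiable into $L^2$, while $\J'\colon H^1\to L^2$ is continuous. Hence
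\[
\frac{\mathrm d}{\mathrm da}\J(v_a)=2\int_{(-a)^+}^\infty\J'(v_a)(s+a)\,|v'(s)|\dd s .
\]
The function $v_a(\cdot+a)$ agrees with $v$ on the interval of integration. Outside it, it lies below $v$ if $a<0$. If $a>0$ it lies above $v$, differs from $v$, and increases with $a$. We now use the monotonicity in $v(r)$ of the integrand in \eqref{eq:grad}, and the fact that $\J'(v)v'=0$. They show that the derivative is non-negative for $a<0$, and that it is negative and non-increasing for $a>0$.

Thus $\J(v_a)\le\J(v)$ for all $a$, and $\J(v_a)\to-\infty$ as $a\to\infty$. Since $v_a\to0$ in $L^2$ as $a\to-\infty$, the family provides a path in $\Gamma$, and $m\le\J(v)$. Finally, $\J(v_a)\ge2aP(v(0))+\int P(v)$ for $a>0$. This forces $P(v(0))<0$, that is, $v(0)>2-\beta$.
\end{proof}

\begin{proposition}\label{prop:limit}
Every sequence $L\to\infty$ has a subsequence along which $\sup_{[-L,L]}|v_L-v|\to0$, where $v\in L^2(\R)$ is a non-zero bell-shaped capped flow with $XY=1$ and $\J(v)=m$.
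\end{proposition}

\begin{proof}
The functions $v_L$ are uniformly Lipschitz and their constants $R_L$ are bounded. Along a subsequence, $R_L\to R$, and $v_L\to v$ and $v_L(L+\cdot)\to\tilde v$ locally uniformly. Both limits are capped flows with the constant $R$, and $v(0)\ge v_c$.

Let $v_1$ and $v_2$ be the limits at infinity of $v$ and $\tilde v$. These numbers are limits of translates, and so are constant capped flows with the same $R$. They therefore belong to $\{0,v_c,\sigma\}$, and $P(v_1)=P(v_2)$ by \eqref{eq:const}. In view of \eqref{eq:P} they have a common value $v_*$. Since $v_L$ is monotone on $[0,L]$, it is close to $v_*$ on all of this interval except for a part of bounded length. Consequently,
\[
\frac1{2L}\int_{-L}^Lf(v_L)\dd s\to f(v_*)
\]
for every continuous $f$.

The second inequality in \eqref{eq:three} and Lemma~\ref{lem:levels} now give $P(v_*)\le0$. The third gives $P(v_*)\ge0$, because $(\sigma-v_*)P'(v_*)=0$. Hence $v_*=0$ and $R=1$. By monotonicity, the convergence is uniform on $[-L,L]$.

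It follows that $P(v_L)\ge0$ on $[-L,L]$ outside a fixed interval. Fatou's lemma and Lemma~\ref{lem:levels} then yield $\J(v)\le m$. In particular $v\in L^2(\R)$, and Lemma~\ref{lem:slide} gives the opposite inequality.
\end{proof}

\section{Dependence on the Froude number}\label{sec:F}

We now show that slow waves stay away from stagnation. The estimate uses nothing but bell-shapedness and the identity $XY=1$, so it applies equally to profiles with a flat top.

\begin{proposition}\label{prop:apriori}
Let $1<F\le5/4$. Let $v\le1$ be continuous, bell-shaped and non-zero, with $v\to0$ at infinity and $XY=1$. Then $v(0)<\frac{49}{50}$.
\end{proposition}

\begin{proof}
The assumption on $F$ means that $\beta\ge\frac{32}{25}$. Put $w_0=1-v(0)$, and suppose that $w_0\le\frac1{50}$. For $p\in(w_0,1)$, let $S(p)\in(0,\infty)$ be half the length of the interval $\{w<p\}$. Then
\[
v=\int_{w_0}^1\chi_{w<p}\dd p,\qquad \Psi'(v)=1-w^2=\int_{w_0}^12p\,\chi_{w<p}\dd p .
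\]
A direct integration gives $\Hh\chi_{(-S,S)}(\zeta)=\sinh\pi S/(\cosh\pi S+\cosh\pi\zeta)$. On the vertical line beneath the crest we thus have
\[
X(it)=1+\frac1\beta\int_{w_0}^1\phi_t\dd p,\qquad Y(it)=1-\frac1\beta\int_{w_0}^1p\,\phi_t\dd p,
\]
where
\[
\phi_t=\frac{\sinh\pi S}{\cosh\pi S+\cos\pi t}.
\]
In particular $X(it)>1$, and so $0<Y(it)<1$. We use this at $t=\frac12$ and as $t\to1$.

Let $\phi=\phi_{1/2}=\tanh\pi S\in(0,1)$ and $q=Y(i/2)\in(0,1)$. Since $X(i/2)=1/q$, we have $q^2X+Y=2q$ at $i/2$, which is to say that
\begin{equation}\label{eq:mid}
\int_{w_0}^1(p-q^2)\,\phi\dd p=\beta(1-q)^2 .
\end{equation}
As $t\to1$, the function $\phi_t$ increases to
\[
\coth\frac{\pi S}2=\frac{1+\sqrt{1-\phi^2}}{\phi}\ge\frac2\phi-\phi .
\]
Positivity of $Y$ therefore gives
\begin{equation}\label{eq:top}
\int_{w_0}^1p\Big(\frac2\phi-\phi\Big)\dd p\le\beta .
\end{equation}
We show that \eqref{eq:mid} and \eqref{eq:top} are incompatible.

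\emph{The case $q\le\frac35$.} The left-hand side of \eqref{eq:mid} is strictly less than
\[
\tfrac12(1-q^2)^2=\tfrac12(1+q)^2(1-q)^2\le\tfrac{32}{25}(1-q)^2,
\]
a contradiction.

\emph{The case $q>\frac35$.} Put
\[
\nu=\frac{(1-q)^2}{9}\le\frac4{225},\qquad p_1=\frac{q^2}{1+\nu}>w_0 .
\]
Subtracting $\nu$ times \eqref{eq:top} from \eqref{eq:mid}, we obtain
\begin{equation}\label{eq:lagrange}
\tfrac89\beta(1-q)^2\le\int_{w_0}^1\Big((1+\nu)(p-p_1)\phi-\frac{2\nu p}{\phi}\Big)\dd p\le\int_{w_0}^1H(p)\dd p,
\end{equation}
where
\[
H(p)=\begin{cases}-2\sqrt{2\nu(1+\nu)\,p\,(p_1-p)},&p<p_1,\\ (1+\nu)(p-p_1)-2\nu p,&p\ge p_1.\end{cases}
\]
Here we used the inequality of arithmetic and geometric means for $p<p_1$, and $\phi\le1$ for $p\ge p_1$. The integral of $H$ is estimated in three parts. First,
\begin{align*}
\int_{p_1}^1H\dd p&=\frac{1-\nu}2-q^2+\frac{(1+3\nu)q^4}{2(1+\nu)^2}\\
&\le\frac{(1-q^2)^2}2-\frac\nu2(1-q^4),
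\end{align*}
since $1+3\nu\le(1+\nu)^3$. Second,
\[
\int_0^{p_1}H\dd p=-\frac{\pi\sqrt2}{4}\,\frac{\sqrt\nu\,q^4}{(1+\nu)^{3/2}}\le-\frac9{25}(1-q)q^4,
\]
since $\pi\sqrt2/4>1.11$ and $(1+\nu)^{-3/2}\ge1-\frac32\nu>0.973$. Third,
\[
-\int_0^{w_0}H\dd p\le\frac{4\sqrt2}{3}\sqrt\nu\,q\,w_0^{3/2}\le\frac2{1125}(1-q).
\]
We insert these bounds in \eqref{eq:lagrange}, use $\beta\ge\frac{32}{25}$, and divide by $1-q$. The result is
\begin{equation}\label{eq:f}
f(q):=\frac9{25}q^4-(1-q)\,b(q)\le\frac2{1125}<0.0018,
\end{equation}
where
\[
b(q)=\frac{(1+q)^2}2+\frac{q^4}{18}-\frac{179}{150}.
\]
On $[\frac35,1]$ we have $b'\ge\frac85$ and $b''\le\frac53$, so that
\[
f''=\tfrac{108}{25}q^2+2b'-(1-q)b''\ge1.55+3.2-0.67>4 .
\]
Moreover, $f(\frac23)=0.002267\ldots$ and $f'(\frac23)=0.05569\ldots$. By Taylor's formula,
\[
f(q)\ge f(\tfrac23)-\tfrac18f'(\tfrac23)^2>0.00226-0.00040>0.0018
\]
throughout that interval. This contradicts \eqref{eq:f}.
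\end{proof}

In the following corollary a stagnation point at the crest is allowed. We ask only that $v$ be absolutely continuous and that \eqref{eq:bernoulli} hold almost everywhere, as is the case for the waves of extreme form in \cite{AT,AFT}.

\begin{corollary}\label{cor:highest}
Every bell-shaped solitary wave with $1<F\le5/4$ satisfies $XY=1$ and $v(0)<\frac{49}{50}$. In particular, a solitary wave of extreme form has $F>5/4$, and its height exceeds $25/32$.
\end{corollary}

\begin{proof}
On $t=1$, equation \eqref{eq:bernoulli} gives
\[
\im\frac1X=-\frac{wv'}{\beta}=-\frac{1}{2\beta}\big(\Psi'(v)\big)' .
\]
Since $1/X$ is bounded, its imaginary part is the Poisson integral of these values, and so equals $\im Y$. Both $1/X$ and $Y$ tend to $1$ at infinity. Hence $XY=1$, and Proposition~\ref{prop:apriori} applies. A wave of extreme form has $v(0)=1$, and its height is $F^2/2$.
\end{proof}

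\section{Solitary waves of the Euler equations}\label{sec:waves}

It remains to check that a flow which stays below the cut-off is a classical water wave. That the surface cannot overhang is well known for gravity waves \cite{Spiel}; we include a short argument.

\begin{proposition}\label{prop:classical}
Let $v$ be a non-constant flow from Proposition~\ref{prop:periodic} or~\ref{prop:limit}, with $v(0)<\sigma$. Then $v$ is smooth, strictly decreasing from crest to trough (or to infinity), and
\[
w|X|^2=R\quad\text{on }t=1,\qquad \re X>0\quad\text{in }\overline{\mathcal S}.
\]
Consequently $Z$ is injective, the free surface is a graph, and the complex potential $F\sqrt R\,\zeta$ defines a steady Euler flow with constant pressure at the surface.
\end{proposition}

\begin{proof}
The bound \eqref{eq:Xbound} holds, and $\im X\le0$ between crest and trough; both properties survive the limit $L\to\infty$. By \eqref{eq:boundary} we have $Y=w\overline X$ almost everywhere on the top, so that $w|X|^2=R$.

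The function $\log|X|$ is thus bounded and harmonic in $|t|<1$, with the Lipschitz boundary values $\frac12\log(R/w)$. By Schauder estimates $X$ is H\"older continuous up to the boundary. Since $v'=\beta\im X$ on the top, iteration gives that $v$ and $X$ are smooth, with bounded derivatives. If $v$ were constant on an interval, then $X$ would be real and of constant modulus there. It would then be constant, and so would $v$.

Next, consider
\[
h=R\,\big(\im X^{-1}\big)^2-\big(1+\beta-\beta\im Z\big).
\]
This function is bounded and subharmonic. It is negative on the bed, and on the top it equals $-R(\re X^{-1})^2$. Hence $h<0$ in $\mathcal S$. Suppose that $\re X=0$ at a point of the top between crest and trough. There $h=0$ and $\im X^{-1}>0$. Hopf's lemma and the Cauchy--Riemann equations give
\[
0<\partial_th=2R\,\im X^{-1}\;\partial_s\re X^{-1},
\]
so $\re X^{-1}$ is strictly increasing at each of its zeros. But $X$ is real and non-zero beneath the crest, and positive on the bed, whence $X(i)>0$. There can therefore be no first zero. Thus $\re X>0$ on the boundary, and by the maximum principle in $\mathcal S$.

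Since $\mathcal S$ is convex, $Z$ is injective. The squared speed at the surface is $F^2R/|X|^2=F^2-2\eta$, which is Bernoulli's condition.
\end{proof}

\begin{theorem}\label{thm:main}
Let $1<F\le5/4$, and let $m$ be the minimax level \eqref{eq:m} with $\sigma=\frac{49}{50}$.
\begin{itemize}
\item[(i)] There is a smooth solitary wave $\eta$ with Froude number $F$ such that $v=2\eta/F^2$ is a critical point of $\J$ at the level $m$. Its surface is an even graph, strictly decreasing on each side of the crest, and
\[
F^2-1<\max\eta<\tfrac{49}{100}F^2 .
\]
It has the least action among all bell-shaped solitary waves with this Froude number.
\item[(ii)] For every sufficiently large $L$, the flow $v_L$ is a critical point of the $2L$-periodic functional $\J$. It defines a smooth Stokes wave with one crest per period, whose height from trough to crest exceeds $F^2-1$. As $L\to\infty$, these waves converge along subsequences to solitary waves as in {\rm(i)}.
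\end{itemize}
\end{theorem}

\begin{proof}
We have $\delta=\frac1{50}<\frac7{25}\le\beta-1$, so Section~\ref{sec:var} applies. Let $v$ be a limit from Proposition~\ref{prop:limit}. By Proposition~\ref{prop:apriori}, $v(0)<\sigma$, and therefore $\J'(v)=0$ on the whole line. Proposition~\ref{prop:classical}, with $R=1$, shows that $\eta=v/\beta$ is a smooth solitary wave of the stated shape. The bounds on its height are the inequalities $2-\beta<v(0)<\sigma$, the first of which comes from Lemma~\ref{lem:slide}.

Let $u$ be any other bell-shaped solitary wave with the same Froude number. By Corollary~\ref{cor:highest} it satisfies $u<\sigma$ and $XY=1$. It is Lipschitz by \eqref{eq:bernoulli}, and $\J'(u)=0$ by \eqref{eq:boundary}. If $u\in L^2(\R)$, then Lemma~\ref{lem:slide} gives $\J(u)\ge m$, and otherwise $\J(u)=\infty$. This proves (i).

Every sequence $L\to\infty$ has a subsequence along which $v_L(0)$ tends to a number in $(2-\beta,\sigma)$ and $v_L(L)$ tends to $0$. Hence $v_L(0)<\sigma$ and $v_L(0)-v_L(L)>2-\beta$ for all large $L$. Part (ii) now follows from Propositions~\ref{prop:periodic}, \ref{prop:limit} and~\ref{prop:classical}.
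\end{proof}

\begin{remark}
The number $5/4$ enters only through Proposition~\ref{prop:apriori}, which uses the identity $XY=1$ at just two points, and we do not expect it to be optimal. For every $F<\sqrt2$, Proposition~\ref{prop:limit} gives either a solitary wave or a flow that reaches the cut-off. The second case must occur once $F\ge1.3451$, by \cite{LW}. Nor can a single mountain-pass level be expected to lead all the way to the highest wave, since the Morse index is unbounded as that wave is approached \cite{Plot}.
\end{remark}

\end{document}
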